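\documentclass{article}
\usepackage[a4paper,total={6in,8in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm}
\allowdisplaybreaks
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\theoremstyle{remark}\newtheorem{remark}{Remark}
\newcommand{\T}{\mathcal{T}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\ba}{\bm{a}}\newcommand{\bx}{\bm{x}}\newcommand{\bz}{\bm{z}}
\newcommand{\bP}{\bm{P}}\newcommand{\bQ}{\bm{Q}}\newcommand{\bS}{\bm{S}}
\newcommand{\bH}{\bm{H}}\newcommand{\bU}{\bm{U}}\newcommand{\bV}{\bm{V}}
\newcommand{\bX}{\bm{X}}\newcommand{\bZ}{\bm{Z}}\newcommand{\bI}{\bm{I}}

\begin{document}
\title{Sparse Phase Retrieval via Any Small Semidefinite Program\\ Needs Nearly Quadratically Many Measurements}
\author{Claude}
\date{Autonomous unpublished manuscript}
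\maketitle

\begin{abstract}
A $k$-sparse signal of dimension $n$ is determined by about $k\log n$ Gaussian magnitude measurements, yet the guarantees for efficient solvers call for about $k^2\log n$. This paper proves that no small semidefinite relaxation closes the gap. Consider any semidefinite program (SDP) of size $R$ whose lift is fixed before the data are seen and which is solved to precision $\sigma$. Put $L=\log(nR/\sigma)$. For $L^{10}\lesssim k\le n/16$, such a program needs on the order of $\min\{n/L,\,k^2/L^{10}\}$ noiseless measurements. The bound uses no complexity assumption and no symmetry, covers every regularizer that an SDP can express, and is tight up to logarithmic factors for programs of polynomial size and precision. The proof rests on a dimension-free approximation result: after averaging over subsamples, any bounded positive semidefinite matrix function of independent data is close to a positive semidefinite function of polylogarithmic degree. This turns low-degree calculations into lower bounds on SDP size. As a second application, refuting random 3-XOR instances with $\mathcal O(n)$ equations requires SDPs of size $\exp(\Omega(n^{1/11}))$.
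\end{abstract}

\section{Introduction}

Phase retrieval (PR) asks for a signal given only the magnitudes of its linear measurements, as in crystallography, microscopy, and diffraction imaging. Sparsity should make the task cheaper. Indeed, $\mathcal O(k\log(n/k))$ Gaussian measurements determine a real $k$-sparse signal stably~\cite{em}. The main algorithmic question in sparse PR is whether a tractable method can work with so few.

Existing solvers are either convex or nonconvex. The convex ones lift $\bx$ to $\bx\bx^\T$ as in PhaseLift~\cite{csv} and add a sparsity penalty~\cite{cprl,lv}. The nonconvex ones refine a sparse spectral estimate, and include sparse AltMinPhase~\cite{njs}, thresholded Wirtinger flow~\cite{clm}, and SPARTA~\cite{sparta}. For signals whose nonzero entries have comparable sizes, all their guarantees need at least on the order of $k^2\log n$ measurements. Better rates are known when a few entries carry much of the energy~\cite{xzw}.

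There is evidence that the quadratic rate is intrinsic. Li and Voroninski showed that it is needed, up to logarithms, by the program penalizing the trace and the $\ell_1$-norm~\cite{lv}. Oymak et al.\ extended this to combinations of norms that each promote one structure~\cite{oymak}. Low-degree polynomial tests meet the same barrier~\cite{av}, and noisy versions of the problem are hard under variants of the planted clique conjecture~\cite{bb,lbp}. These results leave room for a better convex program. In general, a larger relaxation can reduce the sample size~\cite{cj}, and a well-designed one might have reached $k\log n$.

Excluding all relaxations at once is a question of extension complexity. Lee, Raghavendra, and Steurer proved the first superpolynomial bounds on the size of general SDP relaxations~\cite{lrs}. Their hard instances are worst-case ones, and their bounds for approximating constraint satisfaction problems are quasi-polynomial. Subexponential bounds~\cite{kmr} and bounds on random instances~\cite{bcr} are known for linear programs. For SDPs on random instances, the results we know of concern particular hierarchies~\cite{bhk,hkp}. It is a long-standing goal to derive such results from low-degree calculations alone; see~\cite{hkp,hkk}.

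This paper settles the question for sparse PR. Every SDP relaxation of polynomial size and polynomial precision needs $\min\{n,k^2\}/\mathrm{polylog}(n)$ measurements. The result follows from a general theorem that converts a low-degree bound into a bound on SDP size.

Several ingredients are borrowed. Matrix entropy was used in~\cite{lrs} to approximate semidefinite certificates by low-degree squares. The truncated likelihood ratio that serves as a test function is the pseudo-calibration of~\cite{bhk}. Degree is counted in samples as in~\cite{bbh}, and the overlap calculation for sparse PR is close to that of~\cite{av}. The new step is Lemma~\ref{le:peel}. It repeatedly splits off a smooth square and keeps a \emph{positive semidefinite} remainder, so that the degree grows only polylogarithmically in the inverse error.

The paper proceeds as follows. Section~\ref{sec:prob} fixes the measurement model, and Section~\ref{sec:sdp} defines the relaxations. Section~\ref{sec:main} states the results, Section~\ref{sec:proof} proves them, and Section~\ref{sec:con} concludes. Two supporting lemmas are proved in the Appendix.

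Boldface letters denote vectors and matrices, and the superscript $\T$ denotes transposition. The real symmetric $R\times R$ matrices form the space $\mathbb S^R$, and $\mathbb S^R_+$ is its positive semidefinite (PSD) cone. Block-diagonal matrices are written with $\oplus$. For a matrix-valued random variable, $\|\bP\|_{L^2}^2:=\E\|\bP\|_F^2$. Logarithms are natural unless marked, and $c,C,C_0,C_1$ are positive absolute constants.

\section{Sparse Phase Retrieval}\label{sec:prob}

The task is to recover a $k$-sparse $\bx\in\mathbb R^n$, $n\ge2$, up to sign from
\begin{equation}\label{eq:model}
\psi_i=|\ba_i^\T\bx|,\qquad \ba_i\sim\mathcal N(\bm 0,\bI_n)\ \text{i.i.d.},\qquad 1\le i\le m.
\end{equation}
The data contain no noise. A lower bound only gets stronger when the signal class is narrowed. We therefore work with
\[
\Sigma:=\big\{\bz\in\{0,\pm1/\sqrt k\}^n:\ \|\bz\|_0=k\big\},
\]
and reveal this class to the solver. Its members satisfy the assumption on the smallest nonzero entry under which SPARTA is analyzed in~\cite{sparta}.

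\section{Relaxations: Lifted Semidefinite Programs}\label{sec:sdp}

\subsection{The class of programs}

A \emph{lifted program of size $R$} has three components.
\begin{enumerate}
\item[\textbf{C1)}] An affine subspace $\mathcal L\subseteq\mathbb S^R$, an affine objective $f:\mathbb S^R\to\mathbb R$, and an affine read-out $\bX:\mathbb S^R\to\mathbb S^n$.
\item[\textbf{C2)}] For each $\bz\in\Sigma$, a representative $\bQ(\bz)\in\mathcal L\cap\mathbb S_+^R$ with $\bX(\bQ(\bz))=\bz\bz^\T$.
\item[\textbf{C3)}] For each possible measurement $(\ba,\psi)$, affine functions $g_b(\,\cdot\,;\ba,\psi)$ on $\mathbb S^R$, $1\le b\le R^2$. They depend measurably on $(\ba,\psi)$ and obey
\begin{equation}\label{eq:valid}
|g_b(\bQ(\bz);\ba,\psi)|\le\min\big\{1,\ \big||\ba^\T\bz|-\psi\big|\big\}\qquad\text{for all }\bz\in\Sigma.
\end{equation}
\end{enumerate}
The components may depend on $n,k,m$ in any way and need not be efficiently constructible. Given the data, the program is
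\begin{equation}\label{eq:sdp}
\underset{\bZ\in\mathcal L\cap\mathbb S^R_+}{\text{minimize}}~~f(\bZ)\qquad\text{subject to}\quad g_b(\bZ;\ba_i,\psi_i)=0\ \text{ for all }i,b.
\end{equation}
By~\eqref{eq:valid}, the true representative $\bQ(\bx)$ is feasible.

The usual intensity equation corresponds to
\begin{equation}\label{eq:intensity}
g(\bZ;\ba,\psi)=\frac{\ba^\T\bX(\bZ)\ba-\psi^2}{(1+\|\ba\|_2+\psi)^2},
\end{equation}
which satisfies~\eqref{eq:valid}. Hence~\eqref{eq:sdp} includes the minimization of any regularizer that is expressible by a linear, second-order cone, or semidefinite program, subject to the intensity equations. It also includes the sum-of-squares (SoS) relaxation of degree $2d$. There $\bQ(\bz)$ is a moment matrix of size $n^{\mathcal O(d)}$, and the $g_b$ represent the products of~\eqref{eq:intensity} with monomials.

Numerical solvers meet constraints only up to a tolerance. Call $\bZ\in\mathcal L\cap\mathbb S^R_+$ a \emph{$\sigma$-solution} if
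\[
f(\bZ)\le f(\bQ(\bx))\qquad\text{and}\qquad|g_b(\bZ;\ba_i,\psi_i)|\le\sigma\ \text{ for all }i,b.
\]
The program \emph{recovers $\bx$ at precision $\sigma$} if every $\sigma$-solution has $\|\bX(\bZ)-\bx\bx^\T\|_F<1$. If the truth is optimal in~\eqref{eq:sdp}, then any $\sigma$-solution is a legitimate output of a solver run with tolerance $\sigma$. The accuracy demanded here is only that of beating the zero estimate.

\subsection{Certificates}

Let $\cZ$ be a finite set. A \emph{lift of size $R$} is any map $\bQ:\cZ\to\mathbb S^R_+$. A function $F:\cZ\to\mathbb R$ is \emph{certified} by the lift if
\[
F(z)=\tr(\bP\bQ(z))\quad\text{for all }z\in\cZ
\]
for some $\bP\succeq\bm 0$. The certified functions form a convex cone. By duality, they are the inequalities $F\ge0$ that an SDP built on the lift can prove~\cite{gpt,lrs}. When $F$ depends on data, the certificate $\bP$ may be an arbitrary function of those data.

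\section{Main Results}\label{sec:main}

\begin{theorem}[\bf Quadratic barrier]\label{thm:main}
Fix a lifted program of size $R$ and a precision $\sigma\in(0,1]$. Put $L=\log(nR/\sigma)$, and suppose $k\ge CL^{10}$. Draw $\bx$ uniformly from $\Sigma$ and measure it as in~\eqref{eq:model}. With probability at least
\[
1-\frac{4k}{n}-Cm\Big(\frac Ln+\frac{L^{10}}{k^2}\Big),
\]
there is a $\sigma$-solution whose read-out vanishes on every row and column indexed by the support of $\bx$. In particular, if $k\le n/16$ and the program recovers $\bx$ at precision $\sigma$ with probability at least $1/2$, then
\[
m\ge\frac1{8C}\min\Big\{\frac nL,\ \frac{k^2}{L^{10}}\Big\}.
\]
\end{theorem}

\begin{remark}
The dependence on $k$ is optimal. Take the program of size $\mathcal O(n^2)$ with constraints $\bX\succeq\bm 0$, $\tr\bX=1$, $\sum_{j,l}|X_{jl}|\le k$, and~\eqref{eq:intensity}. The matrix $\bm Y=m^{-1}\sum_{i:\psi_i\ge1}\ba_i\ba_i^\T$ has mean $\alpha\bI+\beta\bx\bx^\T$ for constants $\alpha,\beta>0$. By Bernstein's inequality, with high probability all its entries lie within $C\sqrt{\log n/m}$ of their means. Pairing $\bm Y$ with $\bX-\bx\bx^\T$ for a $\sigma$-solution gives
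\[
\|\bX-\bx\bx^\T\|_F^2\le2(1-\bx^\T\bX\bx)\lesssim k\sqrt{\log n/m}+\sigma n.
\]
So $\mathcal O(k^2\log n)$ measurements suffice at precision $n^{-2}$. This is also the sample size in the guarantee for SPARTA. No SDP of polynomial size and precision improves on it by more than logarithmic factors when $n\ge k^2$.
\end{remark}

\begin{remark}
Let $n\ge k^2$, $k\ge16$, and $m\le k^{2-\epsilon}$ with $0<\epsilon\le1$. Then recovery forces $\log(nR/\sigma)\ge ck^{\epsilon/10}$. For $n$ polynomial in $k$, either the size or the inverse precision must be $\exp(\Omega(k^{\epsilon/10}))$. At polynomial precision, the SoS hierarchy thus needs degree $\Omega(k^{\epsilon/10}/\log n)$.
\end{remark}

\begin{remark}
The theorem does not address nonconvex algorithms, programs whose lift or regularizer is chosen after seeing the data, or the case $\sigma=0$. The last restriction may be hard to remove. In a related setting, lower bounds on extension complexity that hold for arbitrarily small margins imply general circuit lower bounds~\cite{hrubes}.
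\end{remark}

Theorem~\ref{thm:main} is derived from a statement about arbitrary empirical losses. Let $(\Omega,\nu)$ be a probability space. Let $\cZ$ be a finite set carrying a probability distribution, and let $z,z'$ denote independent draws from it. To each $z\in\cZ$ attach a measurable loss $\ell(z,\cdot):\Omega\to[0,1]$ and a probability density $\lambda_z\in L^2(\nu)$. Put
\[
\kappa(z,z'):=\E_\nu[\lambda_z\lambda_{z'}]-1.
\]

\begin{theorem}[\bf From low degree to SDP size]\label{thm:general}
Let $\bQ$ be a lift of size $R$, let $0<\tau,p\le1$, and let $\Lambda\ge\log(3Rm/(\tau p))$. Put $M=\lceil200\Lambda m/p\rceil$ and $D=\lceil C_0\Lambda^9\rceil$. Assume the following.
\begin{enumerate}
\item[\textbf{A1)}] The constant $1$ and all the functions $\ell(\cdot,\omega)$ are certified.
\item[\textbf{A2)}] $\E_\nu[\lambda_z\,\ell(z,\cdot)]\le\tau/M$ for all $z\in\cZ$.
\item[\textbf{A3)}] $\E_{z,z'}\sum_{j=0}^D\binom Mj|\kappa(z,z')|^j\le e^\Lambda$.
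\end{enumerate}
Then, for i.i.d.\ samples $\omega_1,\ldots,\omega_m\sim\nu$, the function $\sum_{i=1}^m\ell(\cdot,\omega_i)-\tau$ is certified with probability less than $p$.
\end{theorem}

Condition A2 says that data drawn from $\lambda_z$ are fitted almost perfectly by $z$. Condition A3 bounds the usual low-degree likelihood ratio, with absolute values inserted.

For a second application, split $n$ variables $z_j\in\{\pm1\}$ into three equal groups. A random 3-XOR equation picks one variable from each group and sets their product equal to a random sign.

\begin{corollary}\label{cor:xor}
Draw $m$ such equations independently. Suppose a fixed lift of $\{\pm1\}^n$ of size $R$ certifies, with probability at least $1/2$, that the number of violated equations minus one is nonnegative. Then $\log(nR)\ge c\,(n^{3/2}/m)^{2/11}$.
\end{corollary}

For fixed $\epsilon>0$ and $m$ a large multiple of $n$, with high probability no assignment satisfies more than $(1+\epsilon)m/2$ equations. Therefore, every SDP relaxation in the sense of~\cite{lrs} that approximates Max-3-XOR within a factor $1/2+\epsilon$ has size $\exp(\Omega_\epsilon(n^{1/11}))$. The best earlier bound known to us is the quasi-polynomial one of~\cite{lrs}.

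\section{Proof of Theorem~\ref{thm:main}}\label{sec:proof}

We first show that subsampling makes PSD functions nearly low-degree, and deduce Theorem~\ref{thm:general}. We then show that recovery produces a certificate, and verify A2 and A3 for sparse PR.

A function on a product probability space has \emph{degree at most $D$} if it is a sum of square-integrable functions of at most $D$ coordinates each. Every $u\in L^2$ has an orthogonal Efron--Stein decomposition $u=\sum_ju^{=j}$, in which $\sum_{j\le D}u^{=j}$ is the projection onto the functions of degree at most $D$~\cite{od}. Matrix-valued functions are treated entrywise.

\subsection{Subsampled PSD functions}

\begin{lemma}\label{le:peel}
Let $\bP:\Omega^m\to\mathbb S^R$ be measurable with $\bm 0\preceq\bP\preceq\bI$. Let $\bar\bP(\omega_1,\ldots,\omega_{4m})$ be the average of $\bP(\omega_{i_1},\ldots,\omega_{i_m})$ over all tuples of distinct indices. For every $\epsilon\in(0,1/2]$, there is a PSD-valued function $\bS$ on $\Omega^{4m}$, of degree at most $C\log^9(R/\epsilon)$, such that $\|\bar\bP-\bS\|_{L^2}\le\epsilon$.
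\end{lemma}

\begin{proof}
Set $\epsilon_0=\epsilon^2/16$, $J=\lceil\log_2(R/\epsilon_0)\rceil$, $T=2J^2$, and $\delta=1/T$.

\emph{An erasure chain.} Start from $\xi^T=(\omega_1,\ldots,\omega_{4m})$. Obtain $\xi^{t-1}$ from $\xi^t$ by replacing each coordinate, independently with probability $\delta$, by an erasure symbol $\perp$. Each $\xi^t$ has independent coordinates. For a function $\bH$ of $\xi^{t-1}$, write
\[
\cE\bH:=\E[\bH(\xi^{t-1})\mid\xi^t].
\]
The operator $\cE$ preserves means and the PSD order. It increases neither degrees nor $L^2$-norms.

Let $\bP_0(\xi^0)$ be the average of $\bP$ over all tuples of distinct unerased coordinates, or $\bm 0$ if fewer than $m$ are unerased. Each coordinate survives with probability $(1-\delta)^T\ge1/4$, so at least $m$ survive with probability $\beta\ge1/2$. By symmetry,
\begin{equation}\label{eq:chain}
\cE^T\bP_0=\beta\bar\bP.
\end{equation}

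\emph{Splitting off one square.} Let $\bm 0\preceq\bH\preceq\bI$ be a function of $\xi^{t-1}$, and put $\bU=\bH^{1/2}$. Then
\begin{equation}\label{eq:split}
\cE\bH=(\cE\bU)^2+\bH',\qquad\bH':=\E[(\bU-\cE\bU)^2\mid\xi^t].
\end{equation}
Both terms are PSD, so $\bm 0\preceq\bH'\preceq\bI$. Define $\Phi(\bH):=\E\tr(\bH\log\bH)$. The function $\cE\bU$ is the best $L^2$-approximation of $\bU$ by a function of $\xi^t$. Combining this with Lemma~\ref{le:klein} gives
\begin{equation}\label{eq:drop}
\E\tr\bH'=\E\|\bU-\cE\bU\|_F^2\le\E\big\|\bH^{1/2}-(\cE\bH)^{1/2}\big\|_F^2\le\Phi(\bH)-\Phi(\cE\bH).
\end{equation}
The last step uses $\E\tr(\bH\log\cE\bH)=\Phi(\cE\bH)$ and $\E\tr\bH=\E\tr\cE\bH$. Lemma~\ref{le:klein} applies because $\cE\bH$ is a finite average in which $\bH$ has positive weight.

\emph{Repeated splitting.} Call $\mu=\E\tr\bH$ the mass of $\bH$, and suppose $\mu>\epsilon_0$. All the functions $\cE^s\bH$ have mass $\mu$ and eigenvalues in $[0,1]$. Jensen's inequality yields
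\[
-\mu J\le\mu\log(\mu/R)\le\Phi(\cE^s\bH)\le0.
\]
Among the next $2J$ applications of $\cE$, one therefore lowers $\Phi$ by at most $\mu/2$. Apply~\eqref{eq:split} at that step. By~\eqref{eq:drop}, the remainder has mass at most $\mu/2$. Set the square aside and repeat the procedure on the remainder.

The initial function $\bP_0$ has mass at most $R$. After at most $J$ repetitions, and hence at most $T$ steps, the mass is at most $\epsilon_0$. Carrying all the pieces to the end of the chain, we obtain
\begin{equation}\label{eq:sum}
\beta\bar\bP=\sum_j\cE^{s_j}\big[(\cE\bU_j)^2\big]+\bH_\star.
\end{equation}
The sum has at most $J$ terms, each $s_j\ge0$, and $\bm 0\preceq\bU_j,\bH_\star\preceq\bI$. Moreover, $\|\bH_\star\|_{L^2}^2\le\E\tr\bH_\star\le\epsilon^2/16$.

\emph{Truncation.} Put $\epsilon_1=\epsilon/(12RJ)$, and apply Lemma~\ref{le:l4} to each entry of $\bU_j$. This gives a symmetric $\bV_j$ of degree $\mathcal O(T^4\log(T/\epsilon_1))=\mathcal O(J^9)$ such that every entry of $\bm W_j:=\cE\bU_j-\bV_j$ has $L^4$-norm at most $\epsilon_1$. Since $\bm 0\preceq\cE\bU_j\preceq\bI$,
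\[
\|(\cE\bU_j)^2-\bV_j^2\|_F\le2\|\bm W_j\|_F+\|\bm W_j\|_F^2.
\]
The right side has $L^2$-norm at most $2R\epsilon_1+R^2\epsilon_1^2\le\epsilon/(4J)$. The function $\bS:=\beta^{-1}\sum_j\cE^{s_j}[\bV_j^2]$ is PSD-valued and has degree $\mathcal O(J^9)$. By~\eqref{eq:sum}, it is within $\beta^{-1}(\epsilon/4+\epsilon/4)\le\epsilon$ of $\bar\bP$.
\end{proof}

\subsection{From low degree to SDP size}

\begin{proof}[Proof of Theorem~\ref{thm:general}]
Suppose the probability is at least $p$. Note that $\Lambda\ge1$, and that $R$, $m/p$, and $1/\tau$ are at most $e^\Lambda$.

\emph{Normalization.} Discard the points of $\cZ$ that have probability zero. Restrict all matrices to the range of $\bar\bQ=\E_z\bQ(z)$, and conjugate them by $\bar\bQ^{-1/2}$. This leaves the certified functions unchanged and makes $\E_z\bQ(z)=\bI$. Any certificate of $F$ now has trace $\E_zF(z)$. The set $\cZ_0:=\{z:\tr\bQ(z)\le2R\}$ has probability at least $1/2$. We always choose the certificate of least Frobenius norm, which is a measurable choice.

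\emph{Amplification.} Let $m'=m\lceil40\Lambda/p\rceil$, so that $4m'\le M$ and $m'\le41e^{2\Lambda}$. Put
\[
F(z;\omega):=\sum_{i=1}^{m'}\ell(z,\omega_i)-\tau.
\]
Divide the samples into blocks of size $m$. If the function associated with one block is certified, then so is $F$, by A1. Thus $F$ is certified outside an event of probability at most $e^{-40\Lambda}$.

Off this event, let $\bP_1$ be the certificate of $F$ and let $\bP_2=\bm 0$. On the event, let $\bP_1=\bm 0$, and let $\bP_2$ be the sum of the certificates of the $m'$ losses minus $\tau$ times the certificate of $1$. Then
\[
F=\tr\big((\bP_1+\bP_2)\bQ(z)\big),\qquad\bm 0\preceq\bP_1\preceq m'\bI,\qquad\|\bP_2\|_{L^2}\le2m'e^{-20\Lambda}.
\]
Average this identity over all $m'$-tuples of distinct indices among $4m'$ samples. Apply Lemma~\ref{le:peel} to $\bP_1/m'$ with $\epsilon=e^{-20\Lambda}$. For $C_0$ large enough, we get
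\begin{equation}\label{eq:identity}
\frac14\sum_{i=1}^{4m'}\ell(z,\omega_i)-\tau=\tr(\bS\bQ(z))+\tr(\bm\Delta\bQ(z)).
\end{equation}
Here $\bS(\omega)$ is PSD and has degree at most $D$, while $\|\bm\Delta\|_{L^2}\le3m'e^{-20\Lambda}\le123e^{-18\Lambda}$.

\emph{The test function.} Define
\[
\mu_z(\omega):=\sum_{\mathcal I\subseteq[4m'],\ |\mathcal I|\le D}\ \prod_{i\in\mathcal I}(\lambda_z(\omega_i)-1).
\]
This is the projection of the density $\prod_i\lambda_z(\omega_i)$ onto degree at most $D$. Pairing $\mu_z$ with a function of degree at most $D$ therefore gives the mean of that function under this density. For the left side of~\eqref{eq:identity}, the mean is at most $m'\tau/M-\tau\le-3\tau/4$, by A2. For the first term on the right, it is nonnegative. Hence
\[
\E_\omega\big[\mu_z\tr(\bm\Delta\bQ(z))\big]\le-3\tau/4\qquad\text{for every }z.
\]
Put $\bm G(\omega):=\E_z[\mathbf 1_{\cZ_0}(z)\mu_z(\omega)\bQ(z)]$. Integrating over $\cZ_0$ and applying the Cauchy--Schwarz inequality gives
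\[
3\tau/8\le\|\bm\Delta\|_{L^2}\|\bm G\|_{L^2}.
\]
By orthogonality, $\E_\omega[\mu_z\mu_{z'}]=\sum_{j\le D}\binom{4m'}j\kappa(z,z')^j$. Also, $0\le\tr(\bQ(z)\bQ(z'))\le4R^2$ on $\cZ_0\times\cZ_0$. Condition A3 thus yields $\|\bm G\|_{L^2}^2\le4R^2e^\Lambda$. Altogether $\frac38e^{-\Lambda}\le246e^{-16\Lambda}$, which is false for $\Lambda\ge1$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:xor}]
We may assume $m\le n^{3/2}$. Let $\ell(z,\omega)$ indicate that $z$ violates the equation $\omega$, and let $\lambda_z=2(1-\ell(z,\cdot))$. Then A2 holds because $\lambda_z\ell(z,\cdot)=0$. Appending $\mathcal O(n^3)$ diagonal entries to the lift ensures A1. Take $\tau=1$, $p=1/2$, $\Lambda=C\log(nR)$, and $z$ uniform.

Here $\kappa$ is a product of three independent averages of $n/3$ random signs. Khintchine's inequality gives $\E|\kappa|^j\le(3j/n)^{3j/2}$. The $j$-th term in A3 is then at most $(15M\sqrt D/n^{3/2})^j$. So A3 holds whenever $m\Lambda^{11/2}\le cn^{3/2}$, and Theorem~\ref{thm:general} excludes this case.
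\end{proof}

\subsection{Application to sparse phase retrieval}

Fix the program and a signal $\bx\in\Sigma$, and assume $k\le n/2$. Let $\Sigma_{\bx}$ consist of the members of $\Sigma$ whose support is disjoint from that of $\bx$. Put
\[
\cZ_{\bx}:=\{\bz\in\Sigma_{\bx}:f(\bQ(\bz))\le f(\bQ(\bx))\},\qquad
\ell(\bz,\ba):=\frac1{R^2}\sum_bg_b\big(\bQ(\bz);\ba,|\ba^\T\bx|\big)^2.
\]
By~\eqref{eq:valid}, the loss lies in $[0,1]$. Call a $\sigma$-solution \emph{spurious} if its read-out vanishes on the rows and columns indexed by the support of $\bx$.

\begin{lemma}\label{le:dual}
If $\cZ_{\bx}$ is nonempty, it has a lift of size at most $5R^2$ that does not depend on the sensing vectors and satisfies A1. Whenever no spurious $\sigma$-solution exists, this lift certifies $\sum_{i=1}^m\ell(\cdot,\ba_i)-\sigma^2/R^2$.
\end{lemma}

\begin{proof}
Let $\bm u(\bz)$ list the number $1$ followed by the entries of $\bQ(\bz)$. Define
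\[
\bQ_1(\bz):=\bQ(\bz)\oplus\big[f(\bQ(\bx))-f(\bQ(\bz))\big]\oplus[1],\qquad\bQ_2(\bz):=\bQ_1(\bz)\oplus\bm u(\bz)\bm u(\bz)^\T.
\]
The lift $\bQ_2$ has size $R^2+R+3\le5R^2$. It certifies the square of every affine function of $\bQ(\bz)$, so it satisfies A1.

Let $\mathcal K$ be the set of PSD matrices $\bZ$ in the affine hull of $\bQ(\cZ_{\bx})$ with $f(\bZ)\le f(\bQ(\bx))$. This set is convex, nonempty, and contained in $\mathcal L$. The read-out of each of its members is an affine combination of matrices $\bz\bz^\T$ with $\bz\in\Sigma_{\bx}$, and so vanishes on the support of $\bx$.

Write $g_{ib}=g_b(\cdot;\ba_i,\psi_i)$. If no spurious $\sigma$-solution exists, the image of $\mathcal K$ under $(g_{ib})_{i,b}$ misses the cube $[-\sigma,\sigma]^{mR^2}$. Separating these convex sets gives coefficients with $\sum|c_{ib}|=1$ such that $g:=\sum c_{ib}g_{ib}\ge\sigma$ on $\mathcal K$.

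The last entry of $\bQ_1$ is $1$, so $g-\sigma$ extends to a linear functional on the span $\mathcal V$ of $\bQ_1(\cZ_{\bx})$. A PSD member of $\mathcal V$ with positive last entry is a positive multiple of one whose first block lies in $\mathcal K$. By continuity, the functional is nonnegative on all PSD members of $\mathcal V$. After restriction to the range of $\sum_{\bz}\bQ_1(\bz)$, the space $\mathcal V$ contains a positive definite matrix. Conic duality then represents the functional as $\tr(\bP\,\cdot\,)$ with $\bP\succeq\bm 0$. Thus $\bQ_1$ certifies $g(\bQ(\cdot))-\sigma$.

Finally,
\[
\sum_{i,b}g_{ib}^2-\sigma^2=\sum_{i,b}(g_{ib}-\sigma c_{ib})^2+2\sigma(g-\sigma)+\sigma^2\Big(1-\sum_{i,b}c_{ib}^2\Big).
\]
Evaluated at $\bQ(\bz)$, every term on the right is certified by $\bQ_2$.
\end{proof}

Next we construct the densities. Fix $\theta\in(0,1)$ and $\bz\in\Sigma_{\bx}$, so that $\bz$ is orthogonal to $\bx$. Alter the standard Gaussian law of $\ba$ by giving the standard normal variables $\ba^\T\bx$ and $\ba^\T\bz$ correlation $\theta$ or $-\theta$, each with probability $1/2$. Leave the remaining directions unchanged. By Mehler's formula, the resulting density relative to $\nu=\mathcal N(\bm 0,\bI_n)$ is
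\[
\lambda_{\bz}(\ba)=\sum_{j\text{ even}}\theta^jh_j(\ba^\T\bx)\,h_j(\ba^\T\bz),
\]
where the $h_j$ are the orthonormal Hermite polynomials. By~\eqref{eq:valid},
\begin{equation}\label{eq:fit}
\E_\nu[\lambda_{\bz}\,\ell(\bz,\cdot)]\le\E_\nu\big[\lambda_{\bz}\,(|\ba^\T\bz|-|\ba^\T\bx|)^2\big]\le2(1-\theta).
\end{equation}

\begin{lemma}\label{le:overlap}
Let $\bz,\bz'$ be independent and uniform on $\Sigma_{\bx}$. If $1\le M\le\min\{n/32,\,k^2/(16D)\}$, then
\[
\E\sum_{j=0}^D\binom Mj|\kappa(\bz,\bz')|^j\le2+2(D+1)e^{-k/8}\Big(\frac M{1-\theta}\Big)^D.
\]
\end{lemma}

\begin{proof}
Put $\rho=\bz^\T\bz'$. Under $\nu$, the variable $\ba^\T\bx$ is independent of $(\ba^\T\bz,\ba^\T\bz')$. Hence
\[
\kappa(\bz,\bz')=\sum_{j\ge2\text{ even}}\theta^{2j}\rho^j=\frac{\theta^4\rho^2}{1-\theta^4\rho^2}.
\]
This is at most $1/(1-\theta)$ always, and at most $4\rho^2/3$ when $|\rho|\le1/2$.

Let $H\le k$ be the size of the intersection of the two supports. Given $H$, the variable $k\rho$ is a sum of $H$ independent signs. So $\Pr(|\rho|>1/2)\le2e^{-k/8}$, which accounts for the second term of the bound. Also, $\E[(k\rho)^{2j}\mid H]\le(2j-1)!!\,H^j\le(jH)^j$.

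The $i$-th factorial moment of $H$ is at most $\eta^i$, where $\eta=k^2/(n-k)\le2k^2/n$. The number of partitions of a $j$-set into $i$ blocks is at most $\binom jij^{j-i}$. It follows that $\E H^j\le(\eta+j)^j$. For $1\le j\le D$, using $\binom Mj\le(eM/j)^j$,
\[
\binom Mj\Big(\frac43\Big)^j\E\rho^{2j}\le\Big[4M\Big(\frac2n+\frac j{k^2}\Big)\Big]^j\le2^{-j}.
\]
Summing over $j$ gives the first term.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Put $p=C_1m(L/n+L^{10}/k^2)$, with $C_1$ to be chosen. Taking $C\ge C_1$ large, we may assume $p<1$, $k\le n/4$, and $n\ge15$.

\emph{The set $\cZ_{\bx}$ is usually large.} Let $r=\lfloor n/k\rfloor$. Draw $\bx=\bz_1,\bz_2,\ldots,\bz_r$ uniformly among the tuples in $\Sigma^r$ with disjoint supports. By exchangeability, $\bx$ has the strictly smallest value of $f(\bQ(\cdot))$ with probability at most $1/r$. Given $\bx$, each other $\bz_l$ is uniform on $\Sigma_{\bx}$. If $|\cZ_{\bx}|\le|\Sigma_{\bx}|/(2r)$, a union bound shows that $\bx$ is the strict minimizer with conditional probability at least $1/2$. Hence, with probability at least $1-2/r\ge1-4k/n$,
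\begin{equation}\label{eq:large}
|\cZ_{\bx}|\ge|\Sigma_{\bx}|/(2n).
\end{equation}

\emph{Applying Theorem~\ref{thm:general}.} Fix $\bx$ satisfying~\eqref{eq:large}. Use the uniform distribution on $\cZ_{\bx}$, the lift of Lemma~\ref{le:dual}, $\tau=\sigma^2/R^2$, and $\Lambda=5L$. This $\Lambda$ is admissible because $m/p\le n$. Condition A1 holds by Lemma~\ref{le:dual}. Choosing $1-\theta=\tau/(2M)$ gives A2 by~\eqref{eq:fit}.

For A3, observe that $M\le2000Lm/p\le(2000/C_1)\min\{n,k^2/L^9\}$ and $D=\mathcal O(L^9)$. Lemma~\ref{le:overlap} therefore applies once $C_1$ is large enough. We have $M/(1-\theta)=2M^2/\tau\le e^{3L}$, and $k\ge CL^{10}$ with $C$ large. So the bound in that lemma is at most $3$. By~\eqref{eq:large}, passing from $\Sigma_{\bx}$ to $\cZ_{\bx}$ costs a factor of at most $4n^2$. As $12n^2\le e^\Lambda$, condition A3 holds.

By Theorem~\ref{thm:general} and Lemma~\ref{le:dual}, a spurious $\sigma$-solution exists with conditional probability more than $1-p$. This proves the first assertion. A spurious solution has $\bx^\T\bX(\bZ)\bx=0$, and hence $\|\bX(\bZ)-\bx\bx^\T\|_F\ge1$. The second assertion follows.
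\end{proof}

\section{Concluding Remarks}\label{sec:con}

The quadratic sample size of convex sparse PR does not come from a poor choice of regularizer. It is shared by every lifted SDP of polynomial size and precision, so none of them needs substantially fewer measurements than SPARTA on flat signals. The argument uses the measurement model only through conditions A2 and A3, and Corollary~\ref{cor:xor} shows that it extends beyond PR.

Several questions remain. The exponent $10$ comes largely from Lemma~\ref{le:l4} and is unlikely to be optimal. It would be useful to know whether the tolerance $\sigma$ can be removed for natural subclasses of programs. Complex-valued and structured measurements also call for their own versions of Lemma~\ref{le:overlap}.

\section*{Appendix: Supporting Lemmas}

The first lemma is a standard case of Klein's inequality.

\begin{lemma}\label{le:klein}
If $\bm A,\bm B\succeq\bm 0$ and $\ker\bm B\subseteq\ker\bm A$, then
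\[
\|\bm A^{1/2}-\bm B^{1/2}\|_F^2\le\tr\big(\bm A\log\bm A-\bm A\log\bm B-\bm A+\bm B\big).
\]
\end{lemma}

\begin{proof}
Expand both sides in eigenbases $(a_i,\bm u_i)$ of $\bm A$ and $(b_j,\bm v_j)$ of $\bm B$. Each side becomes a sum with weights $(\bm u_i^\T\bm v_j)^2$. The terms compare by $(\sqrt a-\sqrt b)^2\le a\log(a/b)-a+b$, which follows from $\log t\le t-1$ at $t=\sqrt{b/a}$.
\end{proof}

The second lemma gives polynomial approximation in $L^4$. Its use of complex noise parameters follows work on tail spaces of the discrete cube~\cite{mn,ei}. Its first step is a complex version of an inequality behind Bourgain's bound on low-degree projections~\cite[Ch.~10]{od}.

\begin{lemma}\label{le:l4}
Let $\xi$ have finitely many independent coordinates in $\Omega\cup\{\perp\}$. Obtain $\xi'$ by erasing each coordinate independently with probability $\delta\in(0,1/2]$, and put $\cE u=\E[u(\xi')\mid\xi]$. For every real $u$ with $|u|\le1$ and every integer $D\ge0$, there is a real function $v$ of $\xi$, of degree at most $D$, such that
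\[
\|\cE u-v\|_{L^4}\le\gamma^{-1}e^{-\gamma D},\qquad\gamma:=(\delta/1400)^4.
\]
\end{lemma}

\begin{proof}
For $s,t\in\mathbb C$, the Bregman divergence of $|\cdot|^4$ is
\[
B(s,t):=|s|^4-|t|^4-4|t|^2\operatorname{Re}\big(\bar t(s-t)\big)=2|t|^2|s-t|^2+(|s|^2-|t|^2)^2.
\]
It lies between $1/9$ and $4$ times $(|s|^2+|t|^2)|s-t|^2$. For the lower bound, use the first summand when $|s|\le2|t|$, and the second otherwise. Consequently,
\begin{equation}\label{eq:sym}
B(t,s)\le36B(s,t).
\end{equation}

First consider a single coordinate. For a complex function $\varphi\in L^4$ of $\xi'$, write $\cE\varphi=a+g$ with $a=\E\varphi$. For $\zeta\in\mathbb C$, define $\cE_\zeta\varphi:=a+\zeta g$. Since $\E g=0$,
\begin{equation}\label{eq:fourth}
\E|\cE_\zeta\varphi|^4=|a|^4+\E B(a+\zeta g,a).
\end{equation}
Let $\mathcal D$ be the set of $\zeta$ for which $\cE_\zeta$ is a contraction between the complex $L^4$ spaces. It is convex, because $\cE_\zeta$ is affine in $\zeta$. It contains $1$, by Jensen's inequality.

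\emph{Step 1: $\mathcal D$ contains the disc $|\zeta|\le0.4$.} By~\eqref{eq:fourth}, it suffices to show $B(a+\zeta g,a)\le B(a+g,a)$ pointwise. The case $a=0$ is clear, so scale to $a=1$ and put $r=|g|$. Then
\[
B(1+\zeta g,1)\le0.16\,r^2\big(2+(2+0.4r)^2\big),\qquad B(1+g,1)\ge r^2\big(2+\max\{r-2,0\}^2\big).
\]
The first bound is below the second. For $r\le2$, this is $1.58\le2$. For $r=2+s$ with $s\ge0$, it is $1.58+0.36s+0.03s^2\le2+s^2$.

\emph{Step 2: $\mathcal D$ contains $\zeta_*:=(1+\delta/36)^{1/37}$.} Since $\cE\varphi(\xi)=(1-\delta)\varphi(\xi)+\delta\varphi(\perp)$,
\begin{align*}
\E|\varphi(\xi')|^4-\E|\cE\varphi|^4
&=\E\big[(1-\delta)B(\varphi(\xi),\cE\varphi)+\delta B(\varphi(\perp),\cE\varphi)\big]\\
&\ge\frac\delta{36}\E B(\cE\varphi,\varphi(\perp))\ge\frac\delta{36}\E B(a+g,a).
\end{align*}
The first inequality uses~\eqref{eq:sym}. The second uses the identity $\E B(Y,t)=\E B(Y,\E Y)+B(\E Y,t)$. Therefore
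\[
\E|\varphi(\xi')|^4\ge|a|^4+(1+\delta/36)\,\E B(a+g,a).
\]
For real $\zeta>0$, the function $\beta(\zeta)=B(a+\zeta g,a)$ satisfies $\zeta\beta'(\zeta)=\beta(\zeta)+B(a,a+\zeta g)\le37\beta(\zeta)$. Hence $\beta(\zeta_*)\le(1+\delta/36)\beta(1)$, and~\eqref{eq:fourth} shows $\zeta_*\in\mathcal D$. Note that $\zeta_*\le1.001$ and $1-1/\zeta_*\ge\delta/1400$.

\emph{Step 3: the map $h(w):=\zeta_*(1-(1-w)^{1/4})$ sends the open unit disc into $\mathcal D$.} Write $(1-w)^{1/4}=\varrho e^{i\phi}$, so that $|\phi|<\pi/8$ and $\varrho^4<2\cos4\phi$. If $\varrho\le1$, then $h(w)$ is a convex combination of $\zeta_*$ and $\zeta_*(1-e^{i\phi})$. The latter has modulus at most $2\zeta_*\sin(\pi/16)<0.4$. If $\varrho>1$, then $\varrho<1.19$ and $|\phi|<\pi/12$. In that case $|1-\varrho e^{i\phi}|^2\le0.19^2+1.19(\pi/12)^2<0.12$, so $|h(w)|<0.4$.

\emph{Step 4: many coordinates.} Apply $\cE_{h(w)}$ to each coordinate of $u$ in turn. By Fubini's theorem, the $L^4$-norm does not increase. The result is
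\[
\sum_jh(w)^j(\cE u)^{=j}=\sum_{l\ge0}w^lb_l,
\]
an $L^4$-valued analytic function of norm at most $1$ on the unit disc. Cauchy's estimate gives $\|b_l\|_{L^4}\le1$. Since $h(0)=0$ and $h$ has real Taylor coefficients, $b_l$ is real and has degree at most $l$.

At $w_0=1-(1-1/\zeta_*)^4\le1-\gamma$ we have $h(w_0)=1$, so the series sums to $\cE u$. Take $v=\sum_{l\le D}w_0^lb_l$. The error is at most $w_0^{D+1}/(1-w_0)\le\gamma^{-1}e^{-\gamma D}$.
\end{proof}

\end{document}
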